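\documentclass[10pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bkappa}{\boldsymbol{\kappa}}
\setlist[enumerate]{label=(\arabic*)}

\title[Finitely presented divisible groups]{Finitely presented divisible groups and multiplicatively divisible semirings}
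\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove two embedding theorems on divisibility without commutativity. First, every recursively presented group embeds in a finitely presented divisible group. In particular, non-trivial finitely presented divisible groups exist. Second, every countable lattice-ordered group embeds in a divisible lattice-ordered group which is finitely generated as a group. It follows that the multiplicative reduct of an infinite congruence-simple semiring can be a finitely presented divisible semigroup, and that it can be a finitely generated divisible group.
\end{abstract}
\maketitle

\section{Introduction}
A semigroup is divisible if each of its elements has roots of all orders. A recurring question about semigroups, groups and semirings is which finiteness conditions are compatible with this property.

In the commutative case finite generation leaves only idempotent examples. A finitely generated commutative divisible semigroup is a finite band \cite[Theorem 2.5]{CHS}. Kala and Korbel\'a\v{r} showed that a commutative parasemifield which is finitely generated as a semiring is additively idempotent \cite{KalaKorbelar}. Kepka, Korbel\'a\v{r} and Landsmann conjectured that multiplicative divisibility forces multiplicative idempotence in every finitely generated commutative semiring \cite{KKL}, and Siejwa recently proved this \cite{Siejwa}.

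Without commutativity, finite generation is no obstacle, as Kepka and Korbel\'a\v{r} point out in \cite{KepkaKorbelar}. Guba constructed a non-trivial finitely generated divisible group \cite{Guba}, and Osin embedded every countable group in a two-generated divisible group \cite{Osin}. These groups are obtained by imposing infinitely many small cancellation relations. On the other hand, Higman's theorem \cite{Higman} provides finitely presented groups which contain divisible subgroups, and explicit finitely presented groups containing $\mathbb{Q}$ were found in \cite{BHM}. To our knowledge, it has remained open whether a non-trivial finitely presented group can itself be divisible. Our main result answers this question: every recursively presented group embeds in a finitely presented divisible group (see Theorem \ref{main}).

The multiplicatively cancellative case of Siejwa's theorem rests on the fact that a finitely generated divisible abelian lattice-ordered group is trivial. Our second result shows that no restriction of this kind survives in the non-abelian case. Every countable lattice-ordered group embeds in a divisible one whose underlying group is finitely generated (see Theorem \ref{lattice}). Both results yield infinite congruence-simple multiplicatively divisible semirings (see Corollary \ref{semirings}).

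The proofs use homeomorphisms of the real line, which we read from left to right as time. A root of a homeomorphism can be chosen so that its values up to a given time depend only on the past and on a bounded part of the future. Hence one generator can store, with a delay, roots of all words in the generators, including the words which involve that generator itself. It can also store the auxiliary generators of a Higman embedding. This replaces infinitely many relations by finitely many without enlarging the group.

Several ingredients are classical. The encoding in Lemma \ref{encoding} goes back to B.~H.~Neumann and H.~Neumann \cite{NN}, and was used for homeomorphisms in \cite{CF, LRM}. Lemma \ref{rope} is a form of Higman's rope trick \cite{Higman} and relies on a theorem of Bludov and Glass \cite{BG}. Roots are extracted by conjugating to a translation, as in \cite{Holland}, and labelled homeomorphisms appear in \cite{Thompson}. Generators supported on infinite families of short intervals were used in \cite{HL, MBT}. The self-reference is similar in spirit to that of fixed-point tilings \cite{DRS}.

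\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{background} fixes terminology and lists the results we quote. In Section~\ref{systems} we introduce causal systems of relations and show that each of them can be enforced by a finite presentation. In Section~\ref{groups} we express divisibility by such a system and prove the main theorem. Section~\ref{sec_semirings} treats lattice-ordered groups and semirings.

\section{Background}\label{background}
\subsection{Groups and presentations}
A group $G$, not necessarily abelian, is
\begin{itemize}
\item \emph{divisible} if for all $g\in G$ and $m\geqslant 1$ there is $r\in G$ with $r^m=g$,
\item \emph{recursively presented} if it has a presentation on finitely or countably many generators with a recursively enumerable set of relations,
\item \emph{left-orderable} if it has a total order invariant under left multiplication.
\end{itemize}
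Free groups are left-orderable, and left-orderability is preserved by extensions. We write $[f,g]=fgf^{-1}g^{-1}$, and we identify a relation $u=v$ with the word $uv^{-1}$.

\begin{theorem}\cite{Neumann}\label{neumann}
Every group embeds in a divisible group.
\end{theorem}

\begin{theorem}\cite{BG}\label{bludov_glass}
Every finitely generated, recursively presented, left-orderable group embeds in a finitely presented left-orderable group.
\end{theorem}

\subsection{Semirings and lattice-ordered groups}
As in \cite{Siejwa}, semirings have commutative addition and need not have neutral elements. A semiring is
\begin{itemize}
\item \emph{congruence-simple} if it has precisely two congruences,
\item \emph{multiplicatively divisible} if every element is an $m$-th power for each $m\geqslant1$,
\item a \emph{parasemifield} if it is a group under multiplication.
\end{itemize}
An \emph{$\ell$-group} is a group with a lattice order invariant under multiplication on both sides. Taking $\vee$ as addition turns it into an additively idempotent parasemifield. Embeddings of $\ell$-groups are required to preserve the lattice operations.

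\begin{theorem}\cite{Holland}\label{holland}
Every $\ell$-group embeds in the $\ell$-group of order automorphisms of a chain, ordered pointwise.
\end{theorem}

\begin{construction}\label{completion}
Let $Q$ be a non-empty countable chain and order $Q\times\R$ lexicographically. This chain is dense, has no endpoints and has a countable order-dense subset. Hence its Dedekind completion can be identified with any given open interval $I$. Each set $\{q\}\times\R$ becomes an open subinterval of $I$. Every order automorphism of $Q\times\R$ extends uniquely to an increasing homeomorphism of $I$, and extension preserves products and pointwise maxima.
\end{construction}

\subsection{Labelled homeomorphisms}
Fix a group $B$. A \emph{labelled homeomorphism} is a permutation $g$ of $\R\times B$ of the form
$$g(x,\beta)=\big(\bar g(x),\lambda_g(x)\beta\big),$$
where $\bar g$ is an increasing homeomorphism of $\R$ and the \emph{label} $\lambda_g:\R\to B$ is an arbitrary function. These permutations form a group under composition, the right factor being applied first. Ordinary increasing homeomorphisms are regarded as having label $1$. We denote the translation $x\mapsto x+1$ by $\rho$.

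For $U\subseteq\R$ we say that $f=g$ \emph{on} $U$ if $f$ and $g$ agree on $U\times B$. For open $U$, let $\G(U)$ be the group of all $g$ with $g=1$ on $\R\setminus U$. Thus $f^{-1}g\in\G(U)$ if and only if $f=g$ on $\R\setminus U$. If $g\in\G(U)$, then $\bar g$ preserves each component of $U$. If the open sets $U_n$ are pairwise disjoint, then any elements $g_n\in\G(U_n)$ commute. Their infinite product is again a labelled homeomorphism, because an increasing bijection of $\R$ is continuous.

Put $\|g\|=\sup_x|\bar g(x)-x|$ and let $\Lambda$ be the group of all $g$ with $\|g\|<\infty$. The elements which equal $1$ on some ray $[t,\infty)$ form a normal subgroup of $\Lambda$. The quotient $\Lambda_\infty$ is the group of \emph{germs} at $+\infty$.

\section{Finite presentations from causal systems}\label{systems}
Throughout this section the group $B$ is arbitrary.

\subsection{Encoding elements and relations}
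Fix ordinary homeomorphisms
$$\mu_0\in\G((-2,2)),\qquad \nu_0\in\G((-3,3)),\qquad \kappa_0\in\G((-5,15))$$
such that $\mu_0(-1)=1$, $\nu_0(-2)=2$ and $\kappa_0((-4,14))=(-1,1)$. For $n\geqslant0$ define the word
$$V_n(z,u,v)=[v^{-n}zv^n,u].$$

\begin{lemma}\label{encoding}
For every sequence $(f_n)_{n\geqslant0}$ in $\G((-1,1))$ there is $z\in\G((-3,3))$ such that $V_n(z,\mu_0,\nu_0)=f_n$ for all $n$.
\end{lemma}
\begin{proof}
The intervals $\mu_0^i((-1,1))$, $i\in\Z$, are pairwise disjoint and lie in $(-2,2)$. So $F_n=\prod_{i\geqslant0}\mu_0^if_n\mu_0^{-i}$ belongs to $\G((-2,2))$, and $[F_n,\mu_0]=f_n$. Likewise the intervals $\nu_0^n((-2,2))$ are pairwise disjoint and lie in $(-3,3)$. Put $z=\prod_{n\geqslant0}\nu_0^nF_n\nu_0^{-n}$. Then $\nu_0^{-n}z\nu_0^n$ is the product of $F_n$ and an element which equals $1$ on $[-2,2]$. The latter commutes with $F_n$ and $\mu_0$, and the claim follows.
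\end{proof}

\begin{lemma}\label{rope}
Let $P$ be a recursively enumerable set of relations in the letters $a=(a_1,\ldots,a_k)$. There are further letters $b=(b_1,\ldots,b_r)$ and a finite set $P'$ of relations in $a,b$ such that
\begin{enumerate}
\item in every group, if $(a,b)$ satisfies $P'$, then $a$ satisfies $P$,
\item for every tuple $\alpha$ in $\G((-3,13))$ satisfying $P$ there is a tuple $\Phi(\alpha)$ in $\G((-4,14))$ such that $(\alpha,\Phi(\alpha))$ satisfies $P'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the free group on $a$, let $K$ be the normal closure of $P$ in $F$, and let
$$D=\langle f_1,\ldots,f_k,f_1',\ldots,f_k'\mid w(f)=w(f')\text{ for }w\in K\rangle$$
be the amalgam of two copies of $F$ along $K$. It is finitely generated and recursively presented. The homomorphism $D\to F$ sending $f_i$ and $f_i'$ to $a_i$ is injective on both factors, so its kernel is free \cite{Serre}. Hence $D$ is left-orderable. By Theorem \ref{bludov_glass}, $D$ is a subgroup of a finitely presented left-orderable group $M$. Fix a finite presentation of $M$ and write $f_i,f_i'$ as words in its generators.

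The letters $b$ are the generators of $M$ together with $a_1^*,\ldots,a_k^*,t,c$. The set $P'$ consists of the defining relations of $M$, the relations saying that each $a_i^*$ commutes with the generators of $M$, and
\begin{align}
tf_it^{-1}&=f_ia_i^*, & tf_i't^{-1}&=f_i', \label{rope1}\\
a_i^*&=a_i\cdot ca_i^*c^{-1}, & [a_i,ca_j^*c^{-1}]&=1 \label{rope2}
\end{align}
for all $i,j$.

$(1)$ Let $w\in K$. Conjugating the equality $w(f)=w(f')$ by $t$ and using \eqref{rope1}, we get $w(f)w(a^*)=w(f')$. Thus $w(a^*)=1$. By \eqref{rope2} we have $w(a^*)=w(a)\cdot cw(a^*)c^{-1}$, so $w(a)=1$.

$(2)$ Identify $(-3,13)$ with $(0,1)$ by an increasing homeomorphism, so that $\alpha_i\in\G((0,1))$. The elements $\alpha_i^*=\prod_{n\geqslant0}\rho^n\alpha_i\rho^{-n}$ satisfy $P$. Hence there is a homomorphism $\psi$ on $D$ with $\psi(f_i)=\alpha_i^*$ and $\psi(f_i')=1$. Choose representatives $h_0$ of the cosets $Dh$ in $M$, and put $\theta(dh_0)=\psi(d)$ for $d\in D$. Then $\theta(dh)=\psi(d)\theta(h)$ for all $d\in D$ and $h\in M$.

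We let the letters act on pairs $(h,\xi)$, where $h\in M$ and $\xi\in\R\times B$. The group $M$ acts by left multiplication on $h$, and
$$a_i^*(h,\xi)=(h,\alpha_i^*\xi),\qquad t(h,\xi)=(h,\theta(h)\xi).$$
The letters $a_i$ and $c$ fix all pairs with $h\neq1$, while
$$a_i(1,\xi)=(1,\alpha_i\xi),\qquad c(1,\xi)=(1,\rho\xi).$$
Clearly $a_i^*$ commutes with $M$. For $d\in D$ we have $tdt^{-1}(h,\xi)=(dh,\psi(d)\xi)$, which gives \eqref{rope1}. The relations \eqref{rope2} hold because $\alpha_i^*=\alpha_i\cdot\rho\alpha_i^*\rho^{-1}$ and $\rho\alpha_j^*\rho^{-1}\in\G((1,\infty))$.

Give $M$ a left-invariant order. All the letters then induce order automorphisms of $M\times\R$. By Construction \ref{completion} we may identify the completion of $M\times\R$ with $(-4,14)$, and we do this so that $\{1\}\times(0,1)$ is identified with $(-3,13)$ as at the start of this part. Extend each permutation to the completion, with label $1$ at the added points, and then by the identity outside $(-4,14)$. The relations $P'$ are preserved, and $a_i$ becomes the original element $\alpha_i$.
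\end{proof}

\subsection{Truncations}
For $l\in\Z$ put
$$J_l=(l-1,l+1)+20\Z,\qquad H_l=\G(J_l).$$
The group $H_l$ depends only on $l$ modulo $20$. Its elements satisfy $\|g\|\leqslant2$, and $\rho^pH_l\rho^{-p}=H_{l+p}$.

\begin{construction}
Let $\chi_l(x)=\max\{0,1-\operatorname{dist}(x,l+20\Z)\}$. For $i\geqslant0$ put
$$\omega_i=\tfrac12(\chi_1+\ldots+\chi_i),$$
so that $\omega_0=0$. The function $\omega_i$ is affine between consecutive integers, and its values at consecutive integers differ by at most $\frac12$. Hence $x\mapsto x\pm\omega_i(x)$ are increasing homeomorphisms. For $g\in\Lambda$ let $\Pi_ig$ be the labelled homeomorphism which induces
$$x\mapsto\max\big\{x-\omega_i(x),\ \min\{\bar g(x),\ x+\omega_i(x)\}\big\}$$
on $\R$, and whose label at $x$ is $\lambda_g(x)$ if $\omega_i(x)>0$ and $1$ otherwise. For $i\geqslant1$ put
$$\Delta_ig=(\Pi_{i-1}g)^{-1}\,\Pi_ig.$$
\end{construction}

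\begin{lemma}\label{truncation}
Let $g,g'\in\Lambda$ and let $C\geqslant\|g\|$ be a positive integer. Then
\begin{enumerate}
\item $\Pi_0g=1$, $\Pi_i1=1$, $\|\Pi_ig\|\leqslant\|g\|$ and $\Pi_{40C}\,g=g$,
\item if $g=g'$ on a set $U$, then $\Pi_ig=\Pi_ig'$ on $U$,
\item $\Delta_ig\in H_i$ and $g=(\Delta_1g)(\Delta_2g)\cdots(\Delta_{40C}\,g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $x$ under $\Pi_ig$ lies between $x$ and $\bar g(x)$. Moreover, $\chi_1+\ldots+\chi_{20}=1$, so $\omega_{40C}$ is the constant $C$. This gives $(1)$. The restriction of $\Pi_ig$ to $\{x\}\times B$ depends only on the restriction of $g$ to this set and on $\omega_i(x)$. This gives $(2)$. It also gives $\Delta_ig\in H_i$, since $\omega_i=\omega_{i-1}$ outside $J_i$. The product in $(3)$ telescopes.
\end{proof}

\subsection{Causal maps}
For $g\in\G((-5,15)+20\Z)$ and $j\in\Z$, the $j$-th \emph{block} of $g$ is the element $g[j]\in\G((-5,15))$ which equals $\rho^{-20j}g\rho^{20j}$ on $(-5,15)$. The map $g\mapsto(g[j])_{j\in\Z}$ is an isomorphism onto the full direct power of $\G((-5,15))$, and
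$$(\rho^{20}g\rho^{-20})[j]=g[j-1].$$
Let $\mu,\nu,\kappa$ be the elements all of whose blocks are $\mu_0,\nu_0,\kappa_0$, respectively. Put
$$\ZZ=\big\{z\in\G((-3,3)+20\Z)\mid z[j]=1\text{ for all }j\leqslant0\big\}.$$
Every element of $\ZZ$ equals $1$ on $(-\infty,0]$.

\begin{definition}
Let $L$ be a positive integer. A map $f:\ZZ\to\Lambda$ is \emph{$L$-causal} if $\|f(z)\|\leqslant L$ for all $z\in\ZZ$ and
$$z=z'\text{ on }(-\infty,t]\implies f(z)=f(z')\text{ on }(-\infty,t-L]$$
for all $z,z'\in\ZZ$ and $t\in\R$.
\end{definition}

An $L$-causal map is $L'$-causal for each $L'\geqslant L$. Operations on maps are taken pointwise in $z$.

\begin{lemma}\label{causal}
Let $f$ be $L$-causal and let $g$ be $L'$-causal. Then $fg$ is $(L+L')$-causal, $f^{-1}$ is $2L$-causal, $\Pi_if$ is $L$-causal and $\Delta_if$ is $3L$-causal.
\end{lemma}
\begin{proof}
The bounds on the norms are clear. Let $z=z'$ on $(-\infty,t]$. If $x\leqslant t-L-L'$, then $g(z)$ and $g(z')$ agree on $\{x\}\times B$ and map it into $(-\infty,t-L]\times B$, where $f(z)$ and $f(z')$ agree. If $x\leqslant t-2L$, then $f(z)^{-1}$ maps $\{x\}\times B$ into $(-\infty,t-L]\times B$, so $f(z)^{-1}$ and $f(z')^{-1}$ agree on $\{x\}\times B$. The other two claims now follow from Lemma \ref{truncation}.
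\end{proof}

\subsection{Causal systems}
The map $z\mapsto z$ and the constant maps with values $\rho,\mu,\nu,\kappa$ are $20$-causal. For each of these five maps $f$ and each $i=1,\ldots,800$, introduce a symbol $x$ with \emph{type} $l(x)=i\bmod 20$, \emph{bound} $L(x)=60$ and \emph{value} $x(z)=\Delta_if(z)$. Let $X$ be the finite set of these symbols. By Lemma \ref{truncation}(3), there are words
$$\mathbf z,\ \brho,\ \bmu,\ \bnu,\ \bkappa$$
over $X$ whose values at every $z\in\ZZ$ are $z,\rho,\mu,\nu,\kappa$, respectively. We fix these words.

\begin{definition}
A \emph{causal system} consists of
\begin{itemize}
\item a finite or countable numbered set of symbols $Y\supseteq X$, with computable functions $l:Y\to\Z/20\Z$ and $L:Y\to\{1,2,\ldots\}$,
\item an $L(y)$-causal map $z\mapsto y(z)\in H_{l(y)}$ for each $y\in Y$,
\item a recursively enumerable set $\RR$ of relations over $Y$.
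\end{itemize}
On $X$ the types, bounds and values are the ones given above. We require that each relation in $\RR$ involves symbols of at most two types, and that it holds in $\Lambda$ under the substitution $y\mapsto y(z)$ for every $z\in\ZZ$.
\end{definition}

No computability is required of the maps $z\mapsto y(z)$. The following proposition is the core of the paper. The point is that $G$ is generated by $X$, whatever the system is.

\begin{prop}\label{compression}
For every causal system there are a finitely presented group $G$ generated by $X$, elements $\hat y\in G$ for $y\in Y$, an element $z\in\ZZ$ and a homomorphism $\pi:G\to\Lambda_\infty$ such that
\begin{enumerate}
\item $\hat x=x$ for all $x\in X$, and the elements $\hat y$ satisfy $\RR$,
\item $\pi(\hat y)$ is the germ of $y(z)$ for all $y\in Y$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: relations in finitely many letters.} A \emph{slot} is either a positive integer or a pair $(y,p)\in Y\times\Z$ with
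$$p\geqslant L(y)+4,\qquad p+l(y)\equiv0\pmod{20}.$$
Number the slots computably by $0,1,2,\ldots$, and index the words $V_n$ by slots accordingly. Let $a$ consist of twelve disjoint triples of letters $a^{(i)}$, where $i\in\{0,1,\ldots,10,20\}$, and write $V_n^{(i)}=V_n(a^{(i)})$. We define a set $P$ of relations in $a$. It contains
\begin{equation}\label{delay}
V^{(0)}_{(y,p+20)}=V^{(20)}_{(y,p)}
\end{equation}
for every slot $(y,p)$, and one further relation for each relation in $\RR$, obtained as follows. The types occurring in the given relation lie in $\{l,l+\delta\}$ for some $l\in\Z/20\Z$ and $0\leqslant\delta\leqslant10$. Take the least positive $p\equiv-l\pmod{20}$ such that $p\geqslant L(y)+14$ for all symbols $y$ of the relation, and substitute
\begin{equation}\label{substitution}
y\mapsto V^{(0)}_{(y,p)}\ \text{ if }l(y)=l,\qquad\quad y\mapsto V^{(\delta)}_{(y,p-\delta)}\ \text{ if }l(y)=l+\delta.
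\end{equation}
The set $P$ is recursively enumerable. Let $b=(b_1,\ldots,b_r)$, $P'$ and $\Phi$ be given by Lemma \ref{rope}. If a tuple $\alpha$ in $\G((-3,13))$ does not satisfy $P$, put $\Phi(\alpha)=(1,\ldots,1)$.

\smallskip
\emph{Step 2: the group.} Define the following words over $X$, where $n$ is a slot and $1\leqslant k\leqslant r$:
\begin{gather*}
\mathbf a^{(i)}=(\brho^i\mathbf z\brho^{-i},\ \brho^i\bmu\brho^{-i},\ \brho^i\bnu\brho^{-i}),\qquad W_n=V_n(\mathbf z,\bmu,\bnu),\\
\mathbf b_k=\bkappa^{-1}\brho^{-20}W_k\brho^{20}\bkappa.
\end{gather*}
In the last formula $W_k$ refers to the slot which is the positive integer $k$. For each $x\in X$ fix one slot $(x,p_x)$. Let $G$ be the group with generators $X$ and the finitely many relations
\begin{equation}\label{presentation}
P'(\mathbf a,\mathbf b),\qquad\quad W_{(x,p_x)}=\brho^{p_x}x\brho^{-p_x}\quad(x\in X).
\end{equation}
By Lemma \ref{rope}(1), the tuple $\mathbf a$ satisfies $P$ in $G$. Note that $V_n(\mathbf a^{(i)})=\brho^iW_n\brho^{-i}$. Hence \eqref{delay} shows that the element
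$$\hat y:=\brho^{-p}W_{(y,p)}\brho^{p}\in G$$
does not depend on the choice of the slot $(y,p)$. By \eqref{presentation} we have $\hat x=x$ for $x\in X$. In both cases of \eqref{substitution}, the word substituted for $y$ represents $\brho^p\hat y\brho^{-p}$. Therefore the elements $\hat y$ satisfy $\RR$, which proves $(1)$.

\smallskip
\emph{Step 3: the choice of $z$.} For $z\in\ZZ$, all entries of $\mathbf a(z)$ lie in $\G((-3,13)+20\Z)$. The tuple $\mathbf a(z)[j]$ of their $j$-th blocks depends only on $z[j]$ and $z[j-1]$. Define a tuple $b(z)$ in $\G((-4,14)+20\Z)$ by
$$b(z)[j]=\Phi\big(\mathbf a(z)[j]\big)\qquad(j\in\Z).$$
To each slot $n$ we assign an element $s_n(z)\in H_0$ by
$$s_{(y,p)}(z)=\rho^py(z)\rho^{-p},\qquad s_k(z)=\rho^{20}\kappa\,b_k(z)\,\kappa^{-1}\rho^{-20}\quad(1\leqslant k\leqslant r),$$
and $s_k(z)=1$ for $k>r$.

We claim that $s_n(z)[j]$ depends only on the blocks $z[j']$ with $j'<j$. For $1\leqslant k\leqslant r$ we have $s_k(z)[j]=\kappa_0\,b_k(z)[j-1]\,\kappa_0^{-1}$, which depends only on $z[j-1]$ and $z[j-2]$. Now let $n=(y,p)$ and suppose that $z[j']=z'[j']$ for all $j'<j$. Then $z=z'$ on $(-\infty,20j-3]$, and by causality $s_n(z)=s_n(z')$ on $(-\infty,20j-3-L(y)+p]$. This ray contains $(20j-1,20j+1)$, because $p\geqslant L(y)+4$. The claim follows.

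We may therefore choose the blocks $z[1],z[2],\ldots$ one after another. Once the blocks with $j'<j$ are chosen, all the elements $s_n(z)[j]\in\G((-1,1))$ are determined. Lemma \ref{encoding} then provides $z[j]\in\G((-3,3))$ with $V_n(z[j],\mu_0,\nu_0)=s_n(z)[j]$ for all slots $n$. The resulting element $z\in\ZZ$ satisfies
\begin{equation}\label{fixed_point}
W_n(z)[j]=s_n(z)[j]\qquad\text{for all slots $n$ and all }j\geqslant1.
\end{equation}

\smallskip
\emph{Step 4: the homomorphism.} Every relation in $P$ holds in $\Lambda$ if each $V_n^{(i)}$ is replaced by $\rho^is_n(z)\rho^{-i}$. For \eqref{delay} this is the definition of $s_{(y,p)}$. Each of the other relations becomes the conjugate by $\rho^p$ of a relation in $\RR$, evaluated at $z$.

By \eqref{fixed_point}, the elements $V_n(\mathbf a^{(i)}(z))=\rho^iW_n(z)\rho^{-i}$ and $\rho^is_n(z)\rho^{-i}$ have the same $j$-th block for all $j\geqslant2$ and all $i\in\{0,\ldots,10,20\}$. Consequently, $\mathbf a(z)[j]$ satisfies $P$ for every $j\geqslant2$. By the choice of $\Phi$, the pair $(\mathbf a(z)[j],b(z)[j])$ satisfies $P'$ for these $j$. Thus the germs of $\mathbf a(z)$ and $b(z)$ satisfy $P'$.

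Finally, \eqref{fixed_point} shows that $\mathbf b_k(z)$ has the same germ as $b_k(z)$, and that $W_{(y,p)}(z)$ has the same germ as $\rho^py(z)\rho^{-p}$. Hence the germs of the elements $x(z)$, $x\in X$, satisfy all the relations \eqref{presentation}. They define a homomorphism $\pi:G\to\Lambda_\infty$ with property $(2)$.
\end{proof}

\section{Finitely presented divisible groups}\label{groups}
From now on the group $B$ is divisible. It may be trivial.

\subsection{Causal roots}
\begin{lemma}\label{roots}
Let $f$ be an $L$-causal map and let $m\geqslant1$. There is a $(2L+2)$-causal map $r$ such that $r^m=f$.
\end{lemma}
\begin{proof}
Fix an $m$-th root of every element of $B$. Let $z\in\ZZ$ and write $g=f(z)$. If $\bar g(x)=x$, then $r(z)$ fixes $x$, and its label at $x$ is the chosen root of $\lambda_g(x)$.

Now let $I=(p,q)$ be a component of $\{x\mid\bar g(x)\neq x\}$. Define a point $x_I\in I$ by
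$$x_I=\begin{cases}\min\{p+1,\ (p+q)/2\}&\text{if }p>-\infty,\\ \min\{q-1,\ -2L-2\}&\text{if }p=-\infty.\end{cases}$$
Since $\bar g$ has no fixed point in $I$, there is a unique bijection $\Theta:\R\times B\to I\times B$ with
$$\Theta(\sigma,\beta)=\big(x_I+\sigma(\bar g(x_I)-x_I),\ \beta\big)\ \text{ for }0\leqslant\sigma<1,\qquad\Theta(\sigma+1,\beta)=g\,\Theta(\sigma,\beta).$$
It commutes with right multiplication on $B$, and it induces a monotone homeomorphism $\theta:\R\to I$. Define $r(z)$ on $I\times B$ by
$$r(z)\,\Theta(\sigma,\beta)=\Theta(\sigma+1/m,\beta).$$
Then $r(z)$ is a labelled homeomorphism and $r(z)^m=g$. It sends each $x$ to a point between $x$ and $\bar g(x)$, so $\|r(z)\|\leqslant L$.

Suppose that $z=z'$ on $(-\infty,t]$. All elements of $\ZZ$ agree on $(-\infty,0]$, so we may assume that $t\geqslant0$. The elements $g$ and $g'=f(z')$ agree on $(-\infty,t-L]$. Let $x\leqslant t-2L-2$. We must show that $r(z)$ and $r(z')$ agree on $\{x\}\times B$. This is clear if $\bar g(x)=x$.

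Otherwise, let $I=(p,q)$ and $I'=(p',q')$ be the components containing $x$ for $g$ and $g'$. Then $p=p'$ and $\min\{q,t-L\}=\min\{q',t-L\}$. If $p$ is finite, then $x_I$ depends only on $p$ and $\min\{q,p+2\}$, and $p+2\leqslant t-L$. If $p=-\infty$, then $x_I$ depends only on $\min\{q,-2L-1\}$, and $-2L-1\leqslant t-L$. In both cases $x_I=x_{I'}$ and $x_I\leqslant t-2L$.

Write $x=\theta(\sigma_0)$ and put $K=[\min\{0,\sigma_0\},\ \max\{0,\sigma_0\}+1]$. The endpoints of $\theta(K)$ are among $x,x_I,\bar g(x),\bar g(x_I)$, and all these points are at most $t-L$. Hence $g=g'$ on $\theta(K)$. The bijections $\Theta$ and $\Theta'$ belonging to $g$ and $g'$ agree on $[0,1)\times B$. Whenever $\sigma,\sigma+1\in K$, we have
$$\Theta(\sigma+1,\beta)=g'\,\Theta(\sigma,\beta),\qquad\Theta'(\sigma+1,\beta)=g'\,\Theta'(\sigma,\beta).$$
Induction in both directions gives $\Theta=\Theta'$ on $K\times B$. Since $K$ contains $\sigma_0$ and $\sigma_0+1/m$, the proof is complete.
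\end{proof}

\subsection{Relations involving two types}
A relation saying that a word is an $m$-th power usually involves all twenty types.The next lemma cuts any valid relation into relations which a causal system may contain.

\begin{lemma}\label{grid}
Let $g_1\cdots g_n$ be a word, where each $g_k$ is a symbol of a causal system or the inverse of one. Suppose that $g_1(z)\cdots g_n(z)=1$ for all $z\in\ZZ$. Then the system can be enlarged by finitely many symbols and relations, so that the new relations imply $g_1\cdots g_n=1$ in every group. The new relations, types and bounds can be computed from the word and from the types and bounds of its symbols.
\end{lemma}
\begin{proof}
Let $l_k$ and $L_k$ be the type and the bound of the symbol in $g_k$, and put $C=2(L_1+\ldots+L_n)$ and $S=40C$. The maps $f_k(z)=g_1(z)\cdots g_k(z)$, $0\leqslant k\leqslant n$, are $C$-causal by Lemma \ref{causal}, and $f_0=f_n=1$. Add symbols with bound $3C$ and values
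\begin{align*}
e_{i,k}(z)&=\big(\Pi_if_{k-1}(z)\big)^{-1}\,\Pi_if_k(z)&&(0\leqslant i\leqslant S,\ 1\leqslant k\leqslant n),\\
d_{i,k}(z)&=\Delta_if_k(z)&&(1\leqslant i\leqslant S,\ 0\leqslant k\leqslant n).
\end{align*}
These maps are $3C$-causal. Since $f_{k-1}(z)=f_k(z)$ outside $J_{l_k}$, Lemma \ref{truncation}(2) gives $e_{i,k}(z)\in H_{l_k}$. Also $d_{i,k}(z)\in H_i$. So we give $e_{i,k}$ the type $l_k$ and $d_{i,k}$ the type $i$. For $1\leqslant i\leqslant S$ and $1\leqslant k\leqslant n$, add the relations
\begin{gather}
e_{i-1,k}\,d_{i,k}=d_{i,k-1}\,e_{i,k},\label{square}\\
e_{0,k}=1,\qquad e_{S,k}=g_k,\qquad d_{i,0}=1,\qquad d_{i,n}=1.\label{boundary}
\end{gather}
Each of them involves at most two types. Both sides of \eqref{square} have the value $(\Pi_{i-1}f_{k-1}(z))^{-1}\,\Pi_if_k(z)$, and \eqref{boundary} holds by Lemma \ref{truncation}(1). Thus we again have a causal system.

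In any group satisfying these relations, put $E_i=e_{i,1}\cdots e_{i,n}$. Then \eqref{square} gives $E_{i-1}d_{i,n}=d_{i,0}E_i$. By \eqref{boundary} we obtain $1=E_0=\ldots=E_S=g_1\cdots g_n$.
\end{proof}

\subsection{The embedding theorem}
\begin{prop}\label{divisible}
Every causal system can be enlarged so that the group $G$ given by Proposition \ref{compression} is divisible.
\end{prop}
\begin{proof}
Let $w$ be a non-empty word over $X$, of length $|w|$, and let $m\geqslant1$. By Lemma \ref{causal}, the map $z\mapsto w(z)$ is $120|w|$-causal. By Lemma \ref{roots}, it has an $L$-causal $m$-th root $r$, where $L=240|w|+2$. For $1\leqslant i\leqslant40L$, add a symbol $h_i$ with type $i$, bound $3L$ and value $\Delta_ir(z)$. By Lemma \ref{truncation}(3), the word
$$w\,(h_1h_2\cdots h_{40L})^{-m}$$
has value $1$ for every $z\in\ZZ$. Apply Lemma \ref{grid} to this word.

Do this for all pairs $(w,m)$, with new symbols for each pair. The finitely many types, bounds and relations added for $(w,m)$ are computable from $(w,m)$. Hence the union is a causal system. In the group $G$ obtained from it, Proposition \ref{compression}(1) gives
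$$w=(\hat h_1\hat h_2\cdots\hat h_{40L})^m.$$
Since $X$ generates $G$, every element of $G$ is represented by such a word $w$. Therefore $G$ is divisible.
\end{proof}

\begin{theorem}\label{main}
Every recursively presented group embeds in a finitely presented divisible group. In particular, there exists a non-trivial finitely presented divisible group.
\end{theorem}
\begin{proof}
Let $\Gamma$ be recursively presented. By Theorem \ref{neumann}, we may take for $B$ a divisible group containing $\Gamma$. For $\gamma\in\Gamma$, let $\gamma^*\in H_0$ induce the identity on $\R$ and have label $\gamma$ on $20\Z$ and label $1$ elsewhere. Sending $\gamma$ to the germ of $\gamma^*$ is an injective homomorphism $\iota:\Gamma\to\Lambda_\infty$.

Consider the causal system whose symbols are those of $X$ and the generators of $\Gamma$, and whose relations are the defining relations of $\Gamma$. Here a generator $\gamma$ has type $0$, bound $1$ and constant value $\gamma^*$. Enlarge this system as in Proposition \ref{divisible}, and let $G$ and $\pi$ be given by Proposition \ref{compression}. The group $G$ is finitely presented and divisible. By Proposition \ref{compression}(1), the assignment $\gamma\mapsto\hat\gamma$ on the generators extends to a homomorphism $\Gamma\to G$. Its composition with $\pi$ is $\iota$, so it is injective.
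\end{proof}

\begin{corollary}
A finitely generated group embeds in a finitely presented divisible group if and only if it is recursively presented. Moreover, there is a finitely presented divisible group which contains a copy of every finitely presented group.
\end{corollary}
\begin{proof}
Finitely generated subgroups of finitely presented groups are recursively presented, so the first claim follows from Theorem \ref{main}. For the second, apply the theorem to the free product of the groups given by all finite presentations.
\end{proof}

\section{Multiplicatively divisible semirings}\label{sec_semirings}
In this section $B$ is trivial. Then $\Lambda$ is an $\ell$-group under the pointwise order. The elements with trivial germ form a convex normal $\ell$-subgroup, so $\Lambda_\infty$ is an $\ell$-group as well.

\begin{theorem}\label{lattice}
Every countable $\ell$-group embeds in a divisible $\ell$-group whose underlying group is finitely generated.
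\end{theorem}
\begin{proof}
Let $E$ be a countable $\ell$-group. By Theorem \ref{holland}, it acts faithfully on a chain, with pointwise lattice operations. We may pass to a countable invariant subchain $Q$ on which the action is still faithful. Letting $E$ act on the first coordinate of $Q\times\R$ and applying Construction \ref{completion}, we embed $E$ in the $\ell$-group $\G((-1,1))$. For $e\in E$, let $e^*\in H_0$ be the element all of whose blocks equal $e$. Sending $e$ to the germ of $e^*$ embeds the $\ell$-group $E$ in $\Lambda_\infty$.

We form a causal system without relations. Besides $X$, it has a symbol with type $0$, bound $2$ and constant value $e^*$ for each $e\in E$. For every non-empty word $w$ over $X$, the map $z\mapsto w(z)\vee1$ is $L$-causal with $L=120|w|$. We include symbols with type $i$, bound $3L$ and value $\Delta_i(w(z)\vee1)$ for $1\leqslant i\leqslant40L$. Enlarge the system as in Proposition \ref{divisible}, and let $G$, $z$ and $\pi$ be given by Proposition \ref{compression}.

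The group $\pi(G)$ is finitely generated and divisible, and it contains the copy of $E$. Every $g\in\pi(G)$ is the germ of some $w(z)$. By Lemma \ref{truncation}(3) and Proposition \ref{compression}(2), we have $g\vee1\in\pi(G)$. Since $g\vee h=(gh^{-1}\vee1)h$ and $g\wedge h=(g^{-1}\vee h^{-1})^{-1}$, the subgroup $\pi(G)$ is a sublattice of $\Lambda_\infty$.
\end{proof}

We now return to the question from which we started. By \cite{Siejwa}, a finitely generated commutative multiplicatively divisible semiring is multiplicatively idempotent, and it is trivial if it is also multiplicatively cancellative.

\begin{corollary}\label{semirings}
There are infinite, congruence-simple, additively idempotent, multiplicatively divisible semirings $R_1$ and $R_2$, neither of them multiplicatively idempotent, such that
\begin{enumerate}
\item the multiplicative reduct of $R_1$ is a finitely presented semigroup,
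\item $R_2$ is a parasemifield whose multiplicative group is finitely generated.
\end{enumerate}
\end{corollary}
\begin{proof}
We use the fact that a non-trivial divisible group is infinite.

$(1)$ Let $G$ be a non-trivial finitely presented divisible group. Put $R_1=G\cup\{o\}$, where $o$ is absorbing for both operations, $g+g=g$, and $g+h=o$ for distinct $g,h\in G$. The distributive laws follow from cancellation in $G$. The multiplicative reduct is $G$ with a zero adjoined, so it is divisible and finitely presented. Suppose that a congruence $\sim$ identifies $g\in G$ with some $h\neq g$ in $R_1$. Then $g=g+g\sim g+h=o$. Multiplying by the elements of $G$, we see that $\sim$ is universal.

$(2)$ Let $R$ be a non-trivial $\ell$-group as in Theorem \ref{lattice}, regarded as a parasemifield, and let $x_1,\ldots,x_k$ generate it as a group. A semiring congruence containing all the pairs $(x_i,1)$ is universal. Hence the union of a chain of proper congruences is proper, and by Zorn's lemma $R$ has a maximal proper congruence. The corresponding quotient $R_2$ is congruence-simple and additively idempotent. Its multiplicative reduct is a non-trivial finitely generated divisible group.
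\end{proof}

\begin{remark}
We do not claim that the homomorphism $\pi$ is injective. In particular, our arguments do not decide whether a non-trivial finitely presented divisible group can be torsion-free or simple. Note also that Corollary \ref{semirings}(1) concerns a finite presentation of the multiplicative semigroup, and not a finite presentation in the signature of semirings.
\end{remark}

\end{document}
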